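\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hmargin=3cm,vmargin=3.2cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pr}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\be}{\mathbf{e}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\title{An h-principle for classical solutions of the SQG equation}
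\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the weak closure of the set of smooth solutions of the unforced, inviscid surface quasi-geostrophic equation (SQG) with a given $L^1$ bound. It consists of all weakly continuous curves of mean-zero measures that obey the same bound. In particular, every smooth mean-zero scalar field is a weak limit of classical solutions, uniformly in time. Failure of compactness, known for solutions built by convex integration, thus occurs already for smooth flows.
\end{abstract}

\section{Introduction}

The surface quasi-geostrophic (SQG) equation describes a scalar $\theta:[0,T]\times\T^2\to\R$ carried by the velocity that it generates:
\begin{equation}\label{eq:SQG}
\pr_t\theta+u\cdot\nb\theta=0,\qquad u=\nb^\perp\La^{-1}\theta .
\end{equation}
Here $\T^2=\R^2/\Z^2$, $\La=(-\Delta)^{1/2}$ and $\nb^\perp=(-\pr_2,\pr_1)$. The equation comes from geophysics, and it has been studied as a two-dimensional analogue of the 3D Euler equations since \cite{CMT}. By a \emph{classical solution} we mean a solution in $C^\infty([0,T]\times\T^2)$. Such a solution is determined by its initial datum, and it conserves:
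\begin{enumerate}[(i)]
\item the Hamiltonian $\frac12\int|\La^{-1/2}\theta|^2\,dx$;
\item the distribution function of $\theta$, and hence every $L^p$ norm;
\item the integral $\int\theta\,dx$.
\end{enumerate}

We ask which scalar fields are weak limits of solutions. This is the SQG version of a question of DiPerna and Majda \cite{DM} for the Euler equations. Two opposite answers are known.

The first is \textbf{weak compactness}. The nonlinearity of \eqref{eq:SQG} is continuous on $H^{-1/2}$, so a limit of solutions bounded in $L^\infty_tL^p_x$ with $p>4/3$ is again a solution. This underlies the existence theory of Resnick and Marchand \cite{Res,Mar}. See also \cite{IV}, and \cite{DLP,DY} for the critical exponent $4/3$.

The second is an \textbf{h-principle}. After the nonuniqueness theorem of Buckmaster, Shkoller and Vicol \cite{BSV}, Isett and Ma \cite{IM} proved that every smooth mean-zero field with compact support in time is a weak limit of weak solutions. Convex integration for SQG has since reached the Onsager threshold for the Hamiltonian, both in H\"older spaces \cite{DGR,IL} and, after \cite{BJN}, in Lebesgue spaces \cite{Dai}.

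The approximating solutions in \cite{IM} are rough and have compact support in time, so they violate both (i) and (ii). One may therefore suspect that the h-principle reflects the notion of weak solution more than the dynamics. We show that it holds for classical solutions.

For $A>0$ let $\MM_A$ be the set of signed measures $\mu$ on $\T^2$ with $\mu(\T^2)=0$ and $|\mu|(\T^2)\le A$. It is compact in the weak-$*$ topology, which is induced by the metric
\[
d(\mu,\mu')=\sup\Big\{\int\phi\,d(\mu-\mu'):\ \|\phi\|_{C^1}\le1\Big\}.
\]

\begin{thm}[Weak closure of classical solutions]\label{thm:main}
Let $A,T>0$ and let $f:[0,T]\to\MM_A$ be continuous. Then there are classical solutions $\theta_n$ of \eqref{eq:SQG} on $[0,T]$, with mean zero and $\|\theta_n(t)\|_{L^1}\le A$, such that
\[
\sup_{0\le t\le T}d\big(\theta_n(t),f(t)\big)\to0 .
\]
\end{thm}

Conversely, every uniform limit of such solutions is a continuous curve in $\MM_A$. Thus the integral and the $L^1$ bound are the only information that survives in the limit. For the fields considered in \cite{IM} we obtain the following.

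\begin{thm}[h-principle]\label{thm:h}
Let $f\in C_c^\infty(\R\times\T^2)$ have mean zero at each time. Then there are classical solutions $\theta_n$ of \eqref{eq:SQG} on $[-n,n]$, bounded in $L^\infty_tL^1_x$, such that
\[
\sup_{|t|\le n}\|\La^{-1/2}(\theta_n-f)(t)\|_{L^p}\to0\qquad\text{for every }1\le p<4/3 .
\]
\end{thm}

Adding viscosity does not restore the equation in the limit.

\begin{cor}[Inviscid limit]\label{cor:visc}
Fix $0<\alpha\le1$. Theorem \ref{thm:main} remains true with $\theta_n$ a smooth solution of $\pr_t\theta+u\cdot\nb\theta+\nu_n(-\Delta)^\alpha\theta=0$, for some positive $\nu_n\to0$.
\end{cor}

We make three remarks on the scope of these results.
\begin{enumerate}
\item Existence up to time $T$ is part of the conclusion. No global regularity theory for \eqref{eq:SQG} is used. By mollifying $f$, one sees that mean-zero classical solutions are dense in the space of all continuous curves of mean-zero distributions. In particular, the solutions of \cite{BSV,IM,DGR,IL,Dai} are distributional limits of classical ones.
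\item By weak compactness, $L^1$ cannot be replaced by $L^p$ with $p>4/3$. We do not decide the range $1<p\le4/3$.
\item Our construction gives no uniform bound on the Hamiltonian, whereas the weak solutions in \cite{IM} have $\La^{-1/2}\theta_n$ bounded. So neither h-principle contains the other. We also do not settle the second Onsager conjecture stated in \cite{IM}, on the exponent $1/3$ for the laws (ii).
\end{enumerate}

The proof does not use convex integration. Its main ingredients are as follows.
\begin{enumerate}
\item We represent $f$ by finitely many point vortices on prescribed paths. The Reynolds stress needed to hold them on these paths is supplied by one small, fast dipole that bounces from vortex to vortex. Moving dipoles were introduced as carriers of stress by Bru\`e, Colombo and Kumar \cite{BCK}, and were used for SQG in \cite{BJN}. In those works the dipoles are created and guided by error terms, which later stages of an iteration remove. Here the dipole obeys the unforced equations at all times.
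\item The whole itinerary of the dipole is encoded in its initial direction. We show that scattering by an SQG point vortex can turn a dipole through an arbitrarily large angle, and we select the initial direction by nested intervals. Shooting arguments of this kind are classical in celestial mechanics; compare the shuttling particle in \cite{Xia}. Control of point vortices by an externally driven vortex is studied in \cite{DG,MNR}.
\item We replace the point vortices by smooth cores. As in work of Gallay \cite{Gal} and of D\'avila, del Pino, Musso and Wei \cite{DDMW} on the planar Navier--Stokes and Euler equations, we combine an accurate approximate solution with a weighted energy estimate. Our weight comes from angular momentum, as in \cite{WP}. For earlier work on SQG-type point vortices and their desingularization, see \cite{GR,Ros,ADDMW}.
\end{enumerate}

\section{Point Vortex Flows}

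Write $\La^{-1}\theta=(2\pi)^{-1}G*\theta$. The kernel $G$ is even and smooth away from the origin. Near the origin $G(x)=|x|^{-1}+g(x)$, with $g$ smooth and even. Set $K=\nb^\perp G$. Replacing $\theta$ by $\theta/2\pi$, we may and do assume that $u=K*\theta$. We write $v^\perp=(-v_2,v_1)$.

\begin{defn}
A configuration $z\in(\R^2)^N$ is \textbf{collision-free} if $z_i-z_j\notin\Z^2$ for $i\ne j$. A \textbf{point vortex flow} with strengths $\Ga_1,\dots,\Ga_N\neq0$ is a curve of collision-free configurations solving
\[
\dot z_i=\NN_i(z):=\sum_{j\ne i}\Ga_jK(z_i-z_j).
\]
\end{defn}

Such a flow conserves the momentum $\sum\Ga_iz_i$ and the energy $H(z)=\sum_{i<j}\Ga_i\Ga_jG(z_i-z_j)$. Multiplying all strengths by a positive constant only rescales time.

\section{Main Lemmas}

\begin{lem}[Steering]\label{lem:steer}
Let $N\ge2$ and $\Ga_1,\dots,\Ga_N\in\{-1,1\}$. Let $x:[0,T]\to(\R^2)^N$ be a smooth collision-free path with $\sum\Ga_i\dot x_i=0$, and let $\eta>0$. Then for all sufficiently small $\gamma>0$ there is a point vortex flow on $[0,T]$, with strengths $\Ga_1,\dots,\Ga_N,\gamma,-\gamma$, such that
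\[
|z_i(t)-x_i(t)|<\eta\qquad\text{for }1\le i\le N,\ 0\le t\le T .
\]
\end{lem}

\begin{lem}[Smoothing]\label{lem:smooth}
Let $z$ be any point vortex flow on $[0,T]$, with strengths $\Ga_j$. There is a constant $C$ such that, for all sufficiently small $\ep>0$, equation \eqref{eq:SQG} has a classical solution $\theta=\sum_j\Ga_j\theta_j$ on $[0,T]$ with
\[
\theta_j\ge0,\qquad \int\theta_j(t)\,dx=1,\qquad \operatorname{supp}\theta_j(t)\subset B(z_j(t),C\ep).
\]
\end{lem}

\section{Proof of the Steering Lemma}

In this section $z$, $\NN$ and $H$ refer to the $N$ vortices of strength $\pm1$. Their velocity field is $U(y)=\sum_i\Ga_iK(y-z_i)$. The two remaining vortices form the \emph{dipole}.

\subsection{Equations for the dipole}

Let $w_\pm$ be the positions of the vortices of strength $\pm\gamma$, and put
\[
b=\gamma^{3/2},\qquad q=\tfrac12(w_++w_-),\qquad k=\gamma^{-2}(w_+-w_-)^\perp .
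\]
Then $|w_+-w_-|=b^{4/3}|k|$ and $\gamma(w_+-w_-)=-b^2k^\perp$. Let $\varrho_i=\operatorname{dist}(q,z_i+\Z^2)$ and $\varrho=\min_i\varrho_i$.

Suppose that $z$ lies in a compact set of collision-free configurations, that $|k|$ lies in a compact subset of $(0,\infty)$, and that $\varrho\gtrsim b$. Taylor expansion in $w_+-w_-$ gives
\begin{equation}\label{eq:dipole}
\begin{aligned}
\dot q&=b^{-2}k/|k|^3+U(q)+O(b^{2/3}\varrho^{-2}),\\
\dot k&=-DU(q)^Tk+O(b^{2/3}\varrho^{-3}),\\
\dot z_i&=\NN_i(z)+O(b^2\varrho_i^{-3}).
\end{aligned}
\end{equation}
The second line uses that $DU$ is traceless. Conservation of the momentum and of the energy $H_{\rm tot}$ of all $N+2$ vortices becomes
\begin{align}
\sum_i\Ga_iz_i-b^2k^\perp&=\text{const},\label{eq:mom}\\
H(z)-|k|^{-1}+b^2k\cdot U(q)&=H_{\rm tot}+O(b^{2/3}).\label{eq:energy}
\end{align}

\subsection{Scattering by one vortex}

Near a vortex $z_j$ of strength $\Ga=\pm1$, use the variables $Y=(q-z_j)/b$ and $\tau=t/b^3$. As $b\to0$, the equations \eqref{eq:dipole} converge, uniformly on compact subsets of $\{Y\ne0,\ k\ne0\}$, to
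\begin{equation}\label{eq:ray}
Y'=\frac{k}{|k|^3}+W(Y),\qquad k'=-DW(Y)^Tk,\qquad W(Y)=-\Ga\frac{Y^\perp}{|Y|^3}.
\end{equation}
This system conserves
\[
\ell=Y^\perp\cdot k,\qquad h=-\frac1{|k|}-\frac{\Ga\ell}{|Y|^3},\qquad\text{and hence}\qquad \la:=\Ga\ell h^2 .
\]

\begin{lem}\label{lem:scatter}
There are numbers $0<\la_1<\la_2$ and a function $D$ on $[\la_1,\la_2]$, with $D(\la_1)-D(\la_2)\ge8\pi$, such that the following holds. Let $h$ range over a compact subset of $(-\infty,0)$ and let $R$ be large. Consider a solution of \eqref{eq:ray} with $\la\in[\la_1,\la_2]$ that has $|Y|\ge R$ at some time. Then:
\begin{enumerate}[(a)]
\item The solution is global, and $1\le|h||k|\le4/3$.
\item $|Y|$ decreases from infinity to a minimum, which is bounded above and below independently of $R$, and then increases to infinity. Its derivative is $Y\cdot k/(|Y||k|^3)$.
\item The argument of $k$ changes in total by $\Ga D(\la)$. The changes that occur in the region $|Y|\ge R$ are $O(R^{-2})$.
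\end{enumerate}
\end{lem}

\begin{proof}
A reflection reduces us to $\Ga=1$. The symmetry $(Y,k,\tau)\mapsto(aY,ak,a^3\tau)$ preserves $\la$ and reduces us to $h=-1$, so that $\ell=\la$. Let $(r,\varphi)$ be the polar coordinates of $Y$. Then $|k|^{-1}=1-\ell/r^3$, and
\[
(r')^2=|k|^{-6}\Big(|k|+\frac\ell r\Big)\frac{P(r)}{r(r^3-\ell)},\qquad P(r)=r^4-\ell r^3+\ell^2 .
\]
The minimum of $P$ is attained at $r=3\ell/4$ and equals $\ell^2-27\ell^4/256$. Let $\ell_*=16/\sqrt{27}$. For $\ell>\ell_*$, the largest root $r_0$ of $P$ is simple and lies in $(3\ell/4,\ell)$. On $r\ge r_0$ we have $\ell/r^3\le64/(27\ell^2)\le1/4$. This proves (a) and (b).

On the same region,
\[
\varphi'=\frac1{r^2}\Big(\frac{\ell}{|k|^3}-\frac1r\Big)\ge\frac1{r^2}\Big(\frac{27\ell}{64}-\frac4{3\ell}\Big)\ge\frac{9\ell}{32r^2}.
\]
The total change of $\varphi$ is $2\int_{r_0}^\infty\varphi'/|r'|\,dr<\infty$. As $\ell\downarrow\ell_*$, the root $r_0$ tends to a double root of $P$, so this integral tends to $+\infty$ by Fatou's lemma.

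Since $\ell>0$, the angle from $Y$ to $k$ stays in $(0,\pi)$, and it passes from $\pi$ to $0$. The total change $D(\ell)$ of $\arg k$ therefore also tends to $+\infty$. Take $\la_2=\ell_*+1$ and $\la_1$ close to $\ell_*$. The last assertion in (c) holds because $|k'|\lesssim r^{-3}$ and $|r'|\gtrsim1$ for large $r$.
\end{proof}

\subsection{The available forces}

An \textbf{edge} is a triple $e=(i,j,n)$ with $i\ne j$ and $n\in\Z^2$. It represents the segment from $z_i$ to $z_j+n$, and we put $L_e(z)=z_j+n-z_i$. The edge is \textbf{free} at $z$ if the open segment contains no point of $\bigcup_m(z_m+\Z^2)$. This is an open condition on $z$.

For $v\in\R^2$, let $v\be_i\in(\R^2)^N$ have $v$ in slot $i$ and zero elsewhere. Define
\[
F_e(z)=-\frac{L_e^\perp}{|L_e|^2}\,(\Ga_j\be_j-\Ga_i\be_i)\in\VV:=\Big\{v\in(\R^2)^N:\ \sum\Ga_mv_m=0\Big\}.
\]
The reversed edge $(j,i,-n)$ has the same $F_e$ and the same $|L_e|$. Note also that $\NN(z)\in\VV$.

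\begin{lem}\label{lem:cone}
At every collision-free $z$ there is a finite set $\EE$ of free edges such that $0$ is interior, relative to $\VV$, to the convex hull of $\{F_e(z):e\in\EE\}$. The graph that $\EE$ defines on $\{1,\dots,N\}$ is connected.
\end{lem}

\begin{proof}
For fixed $i\neq j$, the directions of the vectors $L_{(i,j,n)}$ are dense in the circle. So the convex cone generated by all the $F_e$ contains $v(\Ga_j\be_j-\Ga_i\be_i)$ for every $v\in\R^2$, and it equals $\VV$.

Cut any edge at the vortices that lie on it. The pieces have a common direction, so the terms of the intermediate vortices telescope. Hence $F_e$ is a positive combination of the vectors attached to the pieces. A piece joining two images of one vortex contributes zero, and the other pieces are free edges. Thus the free edges already generate $\VV$ as a cone, and finitely many suffice. A disconnected graph could not span $\VV$.
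\end{proof}

\subsection{Choosing the parameters}\label{sec:param}

Extend $x$ smoothly to an interval $[0,T']$ with $T'>T$, keeping it collision-free and keeping its momentum constant. By Lemma \ref{lem:cone} and compactness, there are times $0=T_0<\dots<T_M=T'$, finite connected edge sets $\EE_m$ closed under reversal, and constants $\eta_0\in(0,\eta)$ and $c>0$ with the following properties. On
\[
\KK_m=\{z:\ |z-x(t)|\le\eta_0\text{ for some }t\in[T_{m-1},T_m]\},
\]
all configurations are collision-free, each $e\in\EE_m$ is free, the direction of each $L_e$ varies by less than $\pi$, and the convex hull of $\{F_e(z):e\in\EE_m\}$ contains the ball of radius $c$ in $\VV$.

Choose a constant $E$ so negative that
\[
\si(z):=H(z)-E\ \ge\ 1+c^{-1}\sup_t|\dot x-\NN(x)|\qquad\text{on }\textstyle\bigcup_m\KK_m .
\]
Let $\si_-$ and $\si_+$ be the minimum and maximum of $\si$ on this set. For $t\in[T_{m-1},T_m]$, the velocity $\dot x(t)$ is now a convex combination $\sum_{e\in\EE_m}\alpha_e(\NN+\si F_e)(x(t))$.

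Divide each $[T_{m-1},T_m]$ into cells of length $\Delta$. On each cell, take the weights $\alpha_e$ of its left endpoint $t$, and follow the fields $\NN+\si F_e$ one after another, for times $\alpha_e\Delta$. This defines a piecewise constant choice $e(t)$ and a solution of
\begin{equation}\label{eq:switch}
\dot\zeta=(\NN+\si F_{e(t)})(\zeta),\qquad\zeta(0)=x(0).
\end{equation}
Across a cell, $\zeta-x$ changes by $O(\Delta^2+\Delta|\zeta(t)-x(t)|)$. By Gr\"onwall's inequality we can fix $\Delta$ so small that $|\zeta-x|\le\eta_0/2$ on $[0,T']$.

It remains to realize \eqref{eq:switch} with the dipole. Fix a small $\delta>0$ and $c_0>0$ such that, for $e=(i,j,n)\in\EE_m$ and $z\in\KK_m$, the triangle
\begin{equation}\label{eq:triangle}
\{z_i+v:\ \angle(v,L_e)\le3\delta,\ \ v\cdot L_e\le|L_e|^2\}
\end{equation}
is at distance at least $c_0$ from all vortex images other than $z_i$ and $z_j+n$. Put $B=2\la_2/\si_-^2$. Next fix $R$ large depending on all previous choices. Finally let $b\to0$. Every $o(1)$ below refers to this limit and is uniform in all other variables.

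\subsection{One hop}

We work with a one-parameter family of flows of the $N+2$ vortices. Its initial data depend continuously on a parameter $s$ and satisfy $H_{\rm tot}=E+o(1)$.

\begin{defn}
A \textbf{fan at the vortex $i$} consists of a compact interval $I$ of parameters and a continuous function $t(s)$ on $I$, such that the flows exist on $[0,t(s)]$ and the following hold at time $t(s)$. With $Y=(q-z_i)/b$ measured from the nearest image of $z_i$,
\begin{equation}\label{eq:fan}
|Y|=R,\qquad Y\cdot k>0,\qquad|\ell|\le B,\qquad\frac1{2\si_+}\le|k|\le\frac2{\si_-}.
\end{equation}
Moreover, a continuous branch of $s\mapsto\arg k$ covers an interval of length $4\pi$. The \textbf{state} of the fan is the function
\[
Z(s)=z-b^2k^\perp\,\Ga_i\be_i\qquad\text{at time }t(s).
\]
\end{defn}

Thus $Z=z+O(b^2)$ is the configuration with the momentum of the dipole credited to the vortex $i$.

\begin{lem}\label{lem:hop}
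Let $(I,t)$ be a fan at $i$, with state $Z$, whose configurations $z$ lie in $\KK_m$. Let $e=(i,j,n)\in\EE_m$. If $b$ is small, there is a fan $(I',t')$ at $j$ with $I'\subset I$, whose state $Z'$ satisfies, for every $s\in I'$,
\begin{equation}\label{eq:euler}
(t',Z')=(t,Z)+b^2\,\frac{|L_e|}{\si^2}\,\big(1,\ \NN+\si F_e\big)+o(b^2).
\end{equation}
The coefficients are evaluated at $Z$. During $[t,t']$ the configuration $z$ moves by $O(b^2)$.
\end{lem}

\begin{proof}
\emph{Aiming.} Let $L=L_e(z)$ at time $t(s)$, and let $\hat L=L/|L|$. The angle from $L$ to $k$ covers an interval of length at least $3\pi$. We pass to a subinterval of $I$ on which this angle, modulo $2\pi$, stays in $[-\delta,\delta]$ and takes the values $\pm\delta$ at the two ends. By \eqref{eq:fan}, the angle between $Y$ and $k$ is $O(1/R)$.

\emph{The flight.} We follow the dipole until the \emph{arrival time}, when $(z_j+n-q)\cdot\hat L=Rb$. Let $\xi=(q-z_i)\cdot\hat L$.

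Suppose that, so far, the speed of $q$ is comparable to $b^{-2}$, its velocity makes an angle at most $2\delta$ with $L$, and $z$ has moved by at most $b$. Then $q$ stays in the triangle \eqref{eq:triangle}, and
\[
\varrho\gtrsim\min(\xi,|L|-\xi,c_0)\gtrsim Rb,\qquad dt\sim b^2\,d\xi .
\]
Hence $\int\varrho^{-3}dt\lesssim R^{-2}$. By \eqref{eq:dipole}, $k$ changes by $O(R^{-2})$, we have $\dot q=b^{-2}(k/|k|^3+O(R^{-2}))$, and $z$ moves by $O(b^2)$. These bounds improve the suppositions, which therefore hold until arrival. The arrival condition is met transversally, so the arrival time is continuous in $s$.

\emph{Choosing the impact parameter.} From now on let $Y=(q-z_j-n)/b$, and define $\ell,h,\la$ with $\Ga=\Ga_j$. At arrival, $Y\cdot\hat L=-R$ and $h=-|k|^{-1}+O(R^{-2})$.

At the two ends of our interval, the numbers $Y\cdot\hat L^\perp$ have opposite signs and size at least $c'/b$, for some $c'>0$. The same is then true of $\ell$ and of $\la$. Choose a subinterval $I'$ on which the value of $\la$ at arrival stays in $[\la_1,\la_2]$, and equals $\la_1$ and $\la_2$ at the two ends.

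On $I'$ the quantity $\ell$ is bounded independently of $R$. So $|Y\cdot\hat L^\perp|\le C+3\delta R$, which gives $R\le|Y|\le2R$ and $Y\cdot k<0$ at arrival. By \eqref{eq:energy}, we also have $h=-\si(z)+o(1)$.

\emph{The scattering.} The arrival data thus lie in a compact set of incoming points of the orbits in Lemma \ref{lem:scatter}. Each such orbit crosses the circle $|Y|=R$ outwards exactly once, transversally and after a bounded time $\tau$. By continuous dependence, the true motion is within $o(1)$ of that orbit. It makes its first outward crossing at a time $t'(s)$ that is continuous in $s$ and exceeds the arrival time by $O(b^3)$. During this stage $z$ moves by $O(b^2)$.

At time $t'$, the values of $h$ and $\ell$ are within $o(1)$ of those at arrival. Therefore $|\ell|\le\la_2/\si_-^2+o(1)\le B$ and $|k|^{-1}=\si(z)+O(R^{-3})+o(1)$. This gives \eqref{eq:fan}. At the two ends of $I'$, a continuous branch of the outgoing argument satisfies
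\[
\arg k=\arg L+\Ga_jD(\la)+O(\delta+R^{-2})+o(1).
\]
Since $D(\la_1)-D(\la_2)\ge8\pi$ and $\arg L$ varies by less than $\pi$, we have obtained a fan at $j$.

\emph{The increments.} Let $s\in I'$, and consider the part of the flight where $b^{1/2}\le\xi\le|L|-b^{1/2}$. Its endpoints are within $O(b^{1/2})$ of $z_i$ and of $z_j+n$. On it, $k$ changes by $O(b)$ and $\dot q=b^{-2}(k/|k|^3+O(b))$. By \eqref{eq:energy} we have $|k|^{-1}=\si+o(1)$ there. It follows that
\begin{equation}\label{eq:mid}
k=\hat L/\si+o(1)
\end{equation}
on this part, and that it lasts $b^2|L|/\si^2+o(b^2)$. The rest of $[t,t']$ has length $o(b^2)$. This proves the first component of \eqref{eq:euler}.

Let $t_*$ be the time when $\xi=|L|/2$. On $[t,t_*]$ we have $\varrho_l\gtrsim1$ for all $l\neq i$, so $\dot z_l=\NN_l+O(b^2)$ for these $l$. Together with \eqref{eq:mom} and $\sum\Ga_l\NN_l=0$, this gives
\[
\frac d{dt}\big(z-b^2k^\perp\Ga_i\be_i\big)=\NN(z)+O(b^2).
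\]
On $[t_*,t']$ the same holds with $j$ in place of $i$. Hence
\[
Z'-Z=(t'-t)\,\NN(Z)-b^2k(t_*)^\perp(\Ga_j\be_j-\Ga_i\be_i)+O(b^4).
\]
Substituting \eqref{eq:mid} proves \eqref{eq:euler}.
\end{proof}

\subsection{The itinerary}

Start with $z(0)=x(0)$, and place the dipole near the first vortex with
\[
Y=R(\cos s,\sin s),\qquad k=\si(x(0))^{-1}(\cos s,\sin s),\qquad s\in[0,4\pi].
\]
Here $\ell=0$, so \eqref{eq:energy} gives $H_{\rm tot}=E+o(1)$. This family is a fan at the first vortex, with $t(s)=0$.

Consider in order the finitely many intervals $J\subset[T_{m-1},T_m]$ on which $e(t)$ is a fixed edge $e$. For each of them, first use at most $N$ hops along edges of $\EE_m$ to reach an endpoint of $e$. Then hop back and forth along $e$ a total of
\[
\Big\lfloor b^{-2}\int_J\frac{\si^2}{|L_e|}(\zeta(t))\,dt\Big\rfloor
\]
times. This itinerary does not depend on $s$.

The connecting hops change $(t,Z)$ by $O(b^2)$ in total. For the other hops, \eqref{eq:euler} is an Euler scheme, with step $b^2$ and error $o(b^2)$ per step, for a time change of \eqref{eq:switch}. There are $O(b^{-2})$ steps. By the discrete Gr\"onwall inequality, $(t,Z)$ stays within $o(1)$ of the corresponding point on the graph of $\zeta$, for all parameters in the current interval. In particular the configurations remain in the appropriate $\KK_m$, so Lemma \ref{lem:hop} applies at every step.

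Take any $s$ in the last interval. Its flow exists up to time $T'+o(1)>T$ and satisfies $|z-x|\le\eta_0/2+o(1)<\eta$. This proves Lemma \ref{lem:steer}. \qed

\section{Proof of the Smoothing Lemma}

In this section $z$ and $\NN$ refer to the given point vortex flow, and all constants may depend on it. We write $\{a,a'\}=\nb^\perp a\cdot\nb a'$, $\pr_\varphi=\xi^\perp\cdot\nb$, and $B_r$ for the ball of radius $r$ about the origin.

Let $S$ denote convolution with $|\xi|^{-1}$ on $\R^2$. Localized to a fixed ball, $S$ is a pseudodifferential operator of order $-1$. We will use the standard fact that its iterated commutators with smooth vector fields are again of order $-1$. Their norms between given Sobolev spaces are bounded by a product of $C^m$ norms of the fields, for some fixed $m$.

\subsection{The core}

Fix a radial, radially nonincreasing function $\Theta\in C_c^\infty(B_1)$ with integral $1$. Define smooth radial functions $\rho\ge0$ and $\Omega$, and an operator $\LL$, by
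\[
\nb\Theta=-\rho\,\xi,\qquad\nb S\Theta=-\Omega\,\xi,\qquad\LL v=\Omega v-S(\rho v).
\]
Then $\LL\xi_1=\LL\xi_2=0$, and $\{a,\Theta\}=\rho\,\pr_\varphi a$ for every $a$.

\begin{lem}\label{lem:invert}
Let $F\in C^\infty(\overline{B_4})$ have mean zero on every circle about the origin, and suppose that $\int\rho F\xi\,d\xi=0$. Then there is $\chi\in C^\infty(\overline{B_4})$, depending linearly and continuously on $F$, with $\LL\pr_\varphi\chi=F$.
\end{lem}

\begin{proof}
On the angular mode $m\geq1$, the operator $S$ has kernel
\[
\kappa_m(r,s)=\int_0^{2\pi}\frac{\cos m\alpha}{|r-se^{i\alpha}|}\,d\alpha=2\sqrt\pi\int_0^\infty\tau^{-1/2}e^{-\tau(r^2+s^2)}I_m(2\tau rs)\,d\tau
\]
with respect to $s\,ds$, where $I_m$ is the modified Bessel function. Thus $0<\kappa_m<\kappa_1$ for $m\ge2$ and distinct $r,s>0$. The identity $\LL\xi_1=0$ reads
\begin{equation}\label{eq:Omega}
r\,\Omega(r)=\int\kappa_1(r,s)\rho(s)s^2\,ds .
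\end{equation}
Also $\Omega(0)=\int\rho\,\xi_1^2|\xi|^{-3}d\xi$. So $\Omega>0$ on $\overline{B_4}$.

Since $v\mapsto S(\rho v)$ is compact, $\LL$ is Fredholm on the subspace of $L^2(B_4)$ of functions with zero circular means. The formula $v=\Omega^{-1}(\LL v+S(\rho v))$ shows that $v$ is smooth whenever $\LL v$ is.

Suppose that $v=r\phi(r)e^{im\varphi}$ is in the kernel. Pairing $\LL v=0$ with $\rho\bar v$ and using \eqref{eq:Omega}, we get
\[
\iint\rho(r)\rho(s)r^2s^2\Big[\kappa_1\frac{|\phi(r)|^2+|\phi(s)|^2}2-\kappa_m\operatorname{Re}\big(\phi(r)\overline{\phi(s)}\big)\Big]dr\,ds=0 .
\]
Hence, on $\{\rho>0\}$, the function $\phi$ is constant if $m=1$ and zero if $m\ge2$. Since $\rho v$ determines $v$, the kernel is spanned by $\xi_1,\xi_2$.

An element of the kernel of the adjoint has the form $\rho v$ with $\LL v=0$. So $\LL v=F$ has a smooth solution with zero circular means, given by a bounded right inverse. Finally, the function $\chi=\frac1{2\pi}\int_0^{2\pi}\alpha\,v(e^{i\alpha}\xi)\,d\alpha$ is smooth and solves $\pr_\varphi\chi=v$.
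\end{proof}

\subsection{The approximate solution}

We use corrected centers $z_j^\ep(t)=z_j(t)+O(\ep)$ and functions $\chi_j(t,\xi)=O(\ep^3)$ that are compactly supported in $\xi\in B_4$. Both will be polynomials in $\ep$ with smooth coefficients. Let $\Phi_j(t,\cdot)$ be the time-one map of the vector field $\nb^\perp\chi_j(t,\cdot)$. It preserves area, so $\pr_t\Phi_j=(\nb^\perp a_j)\circ\Phi_j$ for a smooth $a_j$. Define charts
\[
\Psi_j(t,\xi)=z_j^\ep(t)+\ep\,\Phi_j(t,\xi),\qquad\xi\in B_4 .
\]
Their images in $\T^2$ are disjoint for small $\ep$. Let $\theta=\sum_j\Ga_j\ep^{-2}\vartheta_j\circ\Psi_j^{-1}$, with each $\vartheta_j$ supported in $B_3$. Then \eqref{eq:SQG} is equivalent to
\begin{equation}\label{eq:chart}
\pr_t\vartheta_j+\ep^{-3}\big\{(\II\vartheta)_j+\ep^2(\dot z_j^\ep)^\perp\cdot\Phi_j-\ep^3a_j\circ\Phi_j,\ \vartheta_j\big\}=0,
\end{equation}
where
\[
(\II\vartheta)_j(\xi)=\sum_i\Ga_i\int\ep\,G\big(\Psi_j(\xi)-\Psi_i(\xi')\big)\vartheta_i(\xi')\,d\xi' .
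\]
Setting $G_{jj}=g$ and $G_{ji}=G$ for $i\ne j$, we can write
\begin{equation}\label{eq:split}
(\II\vartheta)_j=\Ga_j\big(S(\vartheta_j\circ\Phi_j^{-1})\big)\circ\Phi_j+\ep\sum_i\Ga_i\int G_{ji}\big(\Psi_j(\xi)-\Psi_i(\xi')\big)\vartheta_i(\xi')\,d\xi' .
\end{equation}

Let $\HH_j$ be the first entry of the bracket in \eqref{eq:chart} when every $\vartheta_i$ equals $\Theta$. By \eqref{eq:split}, it is smooth in $(\ep,t,\xi)$ up to $\ep=0$. If it were radial, we would have an exact solution.

\begin{lem}\label{lem:approx}
For every $n\ge3$ one can choose $z_j^\ep$ and $\chi_j$ so that $\HH_j=h_j+E_j$, where $h_j$ is radial in $\xi$ and $E_j=O(\ep^n)$ in $C^m([0,T]\times\overline{B_3})$ for every $m$.
\end{lem}

\begin{proof}
We let $h_j$ be the circular mean of $\HH_j$ and argue by induction. For $n=3$ take $z^\ep=z$ and $\chi_j=0$. Modulo functions independent of $\xi$,
\[
\HH_j=\Ga_jS\Theta+\ep^2\big(\dot z_j-\NN_j(z)\big)^\perp\cdot\xi+O(\ep^3),
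\]
where we used $\nb g(0)=0$. The middle term vanishes.

Suppose that the claim holds for $n$. Let $F_j(t,\xi)$ be the nonradial part of the coefficient of $\ep^n$ in $\HH_j$. Add $\ep^{n-2}\zeta_j(t)$ to $z_j^\ep$, and add $\ep^n\tilde\chi_j$ to $\chi_j$. The first term in \eqref{eq:split} changes by
\[
\ep^n\Ga_j\big(\nb S\Theta\cdot\nb^\perp\tilde\chi_j-S\{\tilde\chi_j,\Theta\}\big)+O(\ep^{n+1})=\ep^n\Ga_j\LL\pr_\varphi\tilde\chi_j+O(\ep^{n+1}).
\]
Modulo functions independent of $\xi$, the remaining terms of $\HH_j$ change by
\[
\ep^n\big(\dot\zeta-D\NN(z)\zeta\big)_j^\perp\cdot\xi+O(\ep^{n+1}).
\]

Choose vectors $c_j(t)$ so that $F_j+c_j^\perp\cdot\xi$ is orthogonal to $\rho\xi_1$ and $\rho\xi_2$. Solve the linear equation $\dot\zeta=D\NN(z)\zeta+c$ on $[0,T]$. Then use Lemma \ref{lem:invert} to solve
\[
\Ga_j\LL\pr_\varphi\tilde\chi_j=-(F_j+c_j^\perp\cdot\xi),
\]
and multiply $\tilde\chi_j$ by a radial cutoff in $C_c^\infty(B_4)$ that equals $1$ on $B_3$. The nonradial term of order $\ep^n$ now vanishes on $\overline{B_3}$.
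\end{proof}

\subsection{The linear estimate}

Write $\vartheta_j=\Theta+w_j$. Since $\{h_j,\Theta\}=0$, equation \eqref{eq:chart} becomes
\begin{equation}\label{eq:w}
\pr_tw_j+\ep^{-3}\{h_j,w_j\}+\ep^{-3}\rho\,\pr_\varphi(\II w)_j=Q_j,
\end{equation}
where
\begin{equation}\label{eq:Q}
Q_j=-\ep^{-3}\{E_j,\Theta+w_j\}-\ep^{-3}\{(\II w)_j,w_j\}.
\end{equation}
A direct energy estimate would lose a factor $e^{C\ep^{-3}}$. The next lemma loses only a power of $\ep$.

\begin{lem}\label{lem:linear}
Let $w$ be a smooth solution of \eqref{eq:w} on $[0,t_0]\subset[0,T]$ with $w(0)=0$. Suppose that the $w_j$ and $Q_j$ are supported in $B_2$ and have integral zero. Then
\[
\sup_{[0,t_0]}\|w\|_{L^2}\le C\ep^{-3}\sup_{[0,t_0]}\|Q\|_{L^2}.
\]
\end{lem}

\begin{proof}
We first claim that if the functions $f_i$ are supported in $B_2$ and have integral zero, then
\begin{equation}\label{eq:rem}
\big\|\nb\big((\II f)_j-\Ga_jSf_j\big)\big\|_{L^2(B_3)}\le C\ep^3\|f\|_{L^2}.
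\end{equation}
For the first term in \eqref{eq:split}, differentiate the conjugate of $S$ along the flow of $\nb^\perp\chi_j$. The derivative is a conjugate of the commutator $[\nb^\perp\chi_j\cdot\nb,S]$, which has order $-1$ and norm $O(\ep^3)$. For the second term, the $\xi$-gradient of the kernel is $\ep^2\nb G_{ji}(z_j^\ep-z_i^\ep)+O(\ep^3)$. Its leading part is independent of $\xi'$, so it annihilates $f_i$. This proves \eqref{eq:rem}.

Let $w_j'$ and $v_j$ solve, with zero initial data,
\[
\pr_tw_j'+\ep^{-3}\{h_j,w_j'\}=Q_j,\qquad\pr_tv_j+\ep^{-3}\{h_j,v_j\}=-\ep^{-3}\pr_\varphi(\II w)_j .
\]
The flow of $\nb^\perp h_j$ preserves circles, so $w_j=w_j'+\rho v_j$. Both summands are supported in $B_2$ and have integral zero, and $\|w'\|_{L^2}\le T\sup\|Q\|_{L^2}$. Moreover,
\[
\frac12\frac d{dt}\int\rho v_j^2=-\ep^{-3}\int\rho v_j\,\pr_\varphi\big(\II(\rho v)+\II w'\big)_j .
\]
The operator $S$ is symmetric and commutes with $\pr_\varphi$, so $\int\rho v_j\,\pr_\varphi S(\rho v_j)=0$. By \eqref{eq:rem}, the quantity $\mathcal A=\sum_j\int\rho v_j^2$ therefore satisfies
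\[
\dot{\mathcal A}\le C\mathcal A+C\ep^{-3}\|w'\|_{L^2}\mathcal A^{1/2}.
\]
Gr\"onwall's inequality and the bound $\|\rho v\|_{L^2}\le C\mathcal A^{1/2}$ finish the proof.
\end{proof}

\subsection{The exact solution}

Solve \eqref{eq:SQG} with the smooth initial datum given by $w(0)=0$. The solution exists and stays smooth as long as its $H^3$ norm is finite \cite{CMT}.

Let $X_j(t,\cdot)$ be the flow of $\ep^{-3}\nb^\perp h_j$. It rotates each circle rigidly, so it preserves $\Theta$. Both it and its inverse have $C^m$ norm $O(\ep^{-3m})$. Put $W_j=w_j\circ X_j$, $\tilde E_j=E_j\circ X_j$ and $(\tilde\II W)_j=(\II w)_j\circ X_j$. Then
\begin{equation}\label{eq:W}
\pr_tW_j+\ep^{-3}\big\{\tilde E_j+(\tilde\II W)_j,\ \Theta+W_j\big\}=0 .
\end{equation}

Below, $\mu\ge3$ denotes a sufficiently large absolute exponent. It accounts for a fixed number of derivatives of the $X_j$, so it does not depend on $n$. The constants $C$ may depend on $n$. We work on a time interval $[0,t_0]$ on which the $W_j$ are supported in $B_2$ and
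\[
\mathcal Y:=\sup_{[0,t_0]}\|W\|_{H^3}\le1 .
\]
Lemma \ref{lem:linear} and \eqref{eq:Q} give
\begin{equation}\label{eq:low}
\mathcal X:=\sup_{[0,t_0]}\|W\|_{L^2}\le C\ep^{-\mu}(\ep^n+\mathcal Y^2).
\end{equation}

We next claim that
\begin{equation}\label{eq:high}
\frac d{dt}\|W\|_{H^3}\le C\ep^{-\mu}\big(\ep^n+\|W\|_{H^2}+\|W\|_{H^3}^2\big).
\end{equation}
Apply $\pr^\alpha$, with $|\alpha|\le3$, to \eqref{eq:W} and pair with $\pr^\alpha W_j$. The terms containing $\tilde E_j$, and the term $\{(\tilde\II W)_j,W_j\}$, obey the usual $H^3$ estimate for transport by a divergence-free field. They give the first and last terms of \eqref{eq:high}, since $\nb\tilde\II$ is bounded on $H^3$ by a fixed power of $\ep^{-1}$.

The remaining term is $V(\tilde\II W)_j$, where $V=\rho\,\pr_\varphi$ is a divergence-free vector field. The smooth kernels in \eqref{eq:split} contribute a fixed power of $\ep^{-1}$ times $\|W\|_{L^2}$ to \eqref{eq:high}. The singular kernel gives $\Ga_jV\tilde SW_j$, where $\tilde S$ is the conjugate of $S$ by the area-preserving map $\Phi_j\circ X_j$.

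The operator $\tilde S$ is symmetric. Its iterated commutators with $V$ and with the coordinate derivatives are conjugates of commutators of $S$ with vector fields of polynomial size in $\ep^{-1}$. So they have order $-1$ and polynomial norm. Thus $[\pr^\alpha,V\tilde S]$ has order at most $2$, and for $f=\pr^\alpha W_j$,
\[
\ep^{-3}\big|\langle V\tilde Sf,f\rangle\big|=\tfrac12\ep^{-3}\big|\langle[V,\tilde S]f,f\rangle\big|\le C\ep^{-\mu}\|W\|_{H^2}\|W\|_{H^3}.
\]
This proves \eqref{eq:high}.

Integrate \eqref{eq:high} and use $\|W\|_{H^2}\le C\mathcal X^{1/3}\mathcal Y^{2/3}$. Young's inequality and \eqref{eq:low} give
\[
\mathcal Y\le C\ep^{-3\mu}\mathcal X+C\ep^{-\mu}(\ep^n+\mathcal Y^2)\le C\ep^{-4\mu}(\ep^n+\mathcal Y^2).
\]
Now fix an integer $n\ge10\mu$. For small $\ep$, the bound $\mathcal Y\le\ep^{5\mu}$ improves to $\mathcal Y\le C\ep^{6\mu}$. Under the same bound the velocity in \eqref{eq:W} is $o(1)$, so $\Theta+W_j$ stays supported in $B_{3/2}$. By continuity, the solution exists and satisfies these bounds on all of $[0,T]$.

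The functions $\theta_j=\ep^{-2}(\Theta+w_j)\circ\Psi_j^{-1}$ are transported by $u$, so they are nonnegative and have integral $1$. They are supported within $C\ep$ of $z_j(t)$. This proves Lemma \ref{lem:smooth}. \qed

\section{The Main Lemmas Imply Theorem \ref{thm:main}}

It suffices to approximate $f$ within a given error, in the metric $\sup_td$.

\subsection{Reduction to two positive densities}

Extend $f$ constantly in time beyond $[0,T]$, mollify it in space and time, and multiply it by a constant slightly less than $1$. We may thus assume that $f$ is smooth, has mean zero, and satisfies $\sup_t\|f(t)\|_{L^1}<A$. For small $\kappa>0$ set
\[
\rho_\pm=\tfrac12\big(\sqrt{f^2+\kappa^2}\pm f\big)+c(t).
\]
We choose the smooth function $c(t)\ge0$ so that $\int\rho_\pm\,dx$ equals a constant $a<A/2$. The two integrals agree because $f$ has mean zero. Then $\rho_\pm>0$ and $f=\rho_+-\rho_-$. The smooth fields $v_\pm=-\rho_\pm^{-1}\nb\Delta^{-1}\pr_t\rho_\pm$ satisfy
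\[
\pr_t\rho_\pm+\nb\cdot(\rho_\pm v_\pm)=0,\qquad\int\rho_\pm v_\pm\,dx=0 .
\]

\subsection{The prescribed paths}

For each sign, choose $N$ distinct points whose empirical measure, normalized to mass $a$, tends to $\rho_\pm(0)$ as $N\to\infty$. Let $x_i^\pm(t)$ be their trajectories under $v_\pm$, lifted to $\R^2$. Then, uniformly in time,
\[
\frac aN\sum_i\delta_{x_i^\pm(t)}\rightharpoonup\rho_\pm(t),\qquad m_\pm(t):=\frac1N\sum_i\dot x_i^\pm(t)\to\frac1a\int\rho_\pm v_\pm\,dx=0 .
\]
Subtract $\int_0^tm_\pm$ from each path of sign $\pm$. The convergence persists, paths of the same sign still do not meet, and now $\sum_i\dot x_i^\pm=0$.

Finally, translate all the negative paths by one small vector. The vectors that cause a collision with a positive path lie on finitely many smooth curves in $\T^2$, so they can be avoided. We obtain $2N$ collision-free paths with constant momentum, such that $\frac aN\sum_i(\delta_{x_i^+}-\delta_{x_i^-})$ is as close to $f$ as we wish.

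\subsection{Conclusion}

Apply Lemma \ref{lem:steer} after rescaling time. It gives a point vortex flow on $[0,T]$ with $2N$ vortices of strengths $\pm a/N$, which follow these paths within $\eta$, and two more of strengths $\pm a\gamma/N$. Apply Lemma \ref{lem:smooth} to this flow. The resulting classical solution $\theta$ has mean zero, and
\[
\|\theta(t)\|_{L^1}=2a+2a\gamma/N\le A
\]
if $\gamma$ is small. For all $t\in[0,T]$,
\[
d\Big(\theta(t),\ \frac aN\sum_i\big(\delta_{x_i^+(t)}-\delta_{x_i^-(t)}\big)\Big)\lesssim a\,(\eta+C\ep+\gamma/N).
\]
Choosing $N$ large, and then $\eta$, $\gamma$ and $\ep$ small in this order, proves Theorem \ref{thm:main}. \qed

\section{The h-principle and the Inviscid Limit}

\begin{proof}[Proof of Theorem \ref{thm:h}]
Take $A>\sup_t\|f(t)\|_{L^1}$. Theorem \ref{thm:main}, on the interval $[-n,n]$, gives a classical solution $\theta_n$ with values in $\MM_A$ and $\sup_{|t|\le n}d(\theta_n(t),f(t))\le1/n$.

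The kernel of $\La^{-1/2}$ behaves like $|x|^{-3/2}$ at the origin. For $p<4/3$ it is therefore an $L^p$ limit of smooth kernels. Hence $\La^{-1/2}:(\MM_A,d)\to L^p$ is a uniform limit of Lipschitz maps, and so it is uniformly continuous. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:visc}]
Fix one of the solutions $\theta_n$ of Theorem \ref{thm:main}, and let $\theta^\nu$ solve the dissipative equation with the same initial datum. The $H^3$ energy estimate for $w=\theta^\nu-\theta_n$ gives
\[
\frac d{dt}\|w\|_{H^3}\le C_n\big(\nu+\|w\|_{H^3}+\|w\|_{H^3}^2\big).
\]
So, for small $\nu$, the solution $\theta^\nu$ is smooth on $[0,T]$, and it tends to $\theta_n$ in $C_tH^3$ as $\nu\to0$. Its mean is zero and its $L^1$ norm does not increase. Choose $\nu_n\le1/n$ so that $\sup_t\|w\|_{H^3}\le1/n$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADDMW} W. Ao, J. D\'avila, M. del Pino, M. Musso, J. Wei. Travelling and rotating solutions to the generalized inviscid surface quasi-geostrophic equation. arXiv:2008.12911.
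\bibitem{BCK} E. Bru\`e, M. Colombo, A. Kumar. Flexibility of two-dimensional Euler flows with integrable vorticity. Preprint, 2024.
\bibitem{BJN} E. Bru\`e, R. Jin, Q.-H. Nguyen. Flexibility for the SQG equation with an $L^{4/3+}$ active scalar. arXiv:2608.16641.
\bibitem{BSV} T. Buckmaster, S. Shkoller, V. Vicol. Nonuniqueness of weak solutions to the SQG equation. \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{CMT} P. Constantin, A. Majda, E. Tabak. Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar. \emph{Nonlinearity} 7 (1994).
\bibitem{Dai} M. Dai. Hamiltonian loss for inviscid SQG in $L^p$ with $p<3$. arXiv:2612.34843.
\bibitem{DGR} M. Dai, V. Giri, R.-O. Radu. An Onsager-type theorem for SQG. Preprint, 2024.
\bibitem{DDMW} J. D\'avila, M. del Pino, M. Musso, J. Wei. Gluing methods for vortex dynamics in Euler flows. \emph{Arch. Ration. Mech. Anal.} 235 (2020).
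\bibitem{DLP} L. De Rosa, M. Latocca, J. Park. Global existence, Hamiltonian conservation and vanishing viscosity for the surface quasi-geostrophic equation. Preprint, 2025.
\bibitem{DY} L. De Rosa, U. K. Yuzbasioglu. Hamiltonian compactness and dissipation for the generalized SQG equation in the inviscid limit. arXiv:2604.19732.
\bibitem{DM} R. DiPerna, A. Majda. Oscillations and concentrations in weak solutions of the incompressible fluid equations. \emph{Comm. Math. Phys.} 108 (1987).
\bibitem{DG} J. Dorsz, O. Glass. Exact controllability of the vortex system by means of a single vortex. arXiv:2209.06483.
\bibitem{Gal} Th. Gallay. Interaction of vortices in weakly viscous planar flows. \emph{Arch. Ration. Mech. Anal.} 200 (2011).
\bibitem{GR} C. Geldhauser, M. Romito. Point vortices for inviscid generalized surface quasi-geostrophic models. arXiv:1812.05166.
\bibitem{IL} P. Isett, S.-Z. Looi. A proof of Onsager's conjecture for the SQG equation. Preprint, 2024.
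\bibitem{IM} P. Isett, A. Ma. A direct approach to nonuniqueness and failure of compactness for the SQG equation. \emph{Nonlinearity} 34 (2021).
\bibitem{IV} P. Isett, V. Vicol. H\"older continuous solutions of active scalar equations. \emph{Ann. PDE} 1 (2015).
\bibitem{Mar} F. Marchand. Existence and regularity of weak solutions to the quasi-geostrophic equations in the spaces $L^p$ or $\dot H^{-1/2}$. \emph{Comm. Math. Phys.} 277 (2008).
\bibitem{MNR} L. Mertz, V. Nersesyan, M. Rissel. Controllability and exponential mixing in singular interacting particle systems. arXiv:2607.08435.
\bibitem{Res} S. Resnick. \emph{Dynamical problems in non-linear advective partial differential equations}. PhD thesis, University of Chicago, 1995.
\bibitem{Ros} M. Rosenzweig. Justification of the point vortex approximation for modified surface quasi-geostrophic equations. arXiv:1905.07351.
\bibitem{WP} Y. H. Wan, M. Pulvirenti. Nonlinear stability of circular vortex patches. \emph{Comm. Math. Phys.} 99 (1985).
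\bibitem{Xia} Z. Xia. The existence of noncollision singularities in Newtonian systems. \emph{Ann. of Math.} 135 (1992).
\end{thebibliography}

\end{document}
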